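\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\rm(\roman{enumi})}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\blk}{blk}
\DeclareMathOperator{\pos}{pos}

\begin{document}

\title{Randomness expansion and no-signalling adversaries\\ with a constant number of devices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a user who wants to turn a short random seed into a long private random string with the help of untrusted devices with memory. The devices and the adversary are constrained only by the no-signalling principle. Colbeck and Kent left security in this setting as an open problem. We show that twelve devices produce $m$ composably secure bits, with error $\eps$, from a seed of $(\eps^{-1}\log m)^{O(1)}$ bits. Each further set of six devices lowers the seed length by one level of the inverse Ackermann hierarchy, so that every primitive recursive rate of expansion is attained with a constant number of devices. The honest devices are quantum. We also prove that adaptivity is necessary: the best non-adaptive protocols with $k$ devices expand $s$ bits to $s^{\Theta(k)}$ bits.
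\end{abstract}

\section{Introduction}

We study device-independent randomness expansion without assuming that quantum theory is correct. A classical user holds $s$ random bits and a few isolated devices, which may have been built by an eavesdropper, Eve. The user queries the devices many times, and then either aborts or outputs $m\gg s$ bits. The only assumption is that no device can signal to another device, to Eve, or to its own past. Eve keeps a system correlated with the devices, and may postpone measuring it. The following example shows why this freedom matters.

\begin{exa}\label{ex:pad}
Suppose that the output is used as a one-time pad, and that Eve has a guess for the message. From the ciphertext she computes a candidate $\kappa$ for the pad, and she then chooses a measurement designed to check this particular candidate. Her result should tell her almost nothing. A bound on the probability that a fixed measurement guesses the pad does not ensure this. We shall see in Section~\ref{sec:upper} that, against any non-adaptive protocol with two devices and $m\gg s^3$, Eve can tell the true output from a uniform string with advantage $1/2$.
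\end{exa}

Colbeck and Kent \cite{CK}, who introduced private randomness expansion, left its security against such an adversary as an open problem. To the best of our knowledge, no protocol with a bounded number of devices was known to achieve even superlinear expansion with composable security in this setting.

Our first main result, Theorem~\ref{thm:main}, gives such protocols. Twelve devices expand $s$ bits to $\exp(s^{\Omega(1)})$ bits, eighteen devices give a tower of exponentials of height $\Omega(\log s)$, and a suitable constant number of devices beats any given primitive recursive function. The proof has two ingredients. One is a protocol with polynomial expansion, which adds the outputs of several pairs of devices and tests each pair along a locally decodable code. The other is a test for three devices, which quantum devices pass with certainty. It turns a string hidden from these three devices into a string hidden from all the others, and multiplies the error only by a constant. This allows us to reuse devices many times.

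Our second main result, Theorem~\ref{thm:nonadaptive}, determines what can be done when the inputs to the devices depend on the seed alone. With $k$ devices, the largest output length lies between $s^{\lfloor k/2\rfloor/2-o(1)}$ and $O_k(s^{k+1})$. In particular, the non-adaptive protocols with exponential expansion of \cite{VV,MS}, which are secure against quantum adversaries, are insecure against no-signalling ones.

\subsection{Related literature}

Against quantum adversaries, exponential expansion was proved by Vazirani and Vidick \cite{VV}, and with noise tolerance by Miller and Shi \cite{MS}. Coudron and Yuen \cite{CY} obtained unbounded expansion with eight devices; see also \cite{MS}, which uses the equivalence lemma of Chung, Shi and Wu \cite{CSW}. These proofs depend on the Hilbert space formalism. Feeding the output of some devices to others was studied by Fehr, Gelles and Schaffner \cite{FGS}. From \cite{CY} we take the plan of alternating an expanding step with a step that makes the string private again.

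Lower bounds on min-entropy that need only no-signalling are known when the adversary holds at most classical information \cite{Pir,CVY}. More recently, Ramanathan, Liu and Wu \cite{RLW} proved that min-entropy accumulates linearly against time-ordered no-signalling adversaries. The usual passage from min-entropy to secrecy is not available here, because hashing faces strong limitations for devices with memory \cite{AT,SW}. Hashing does work if a separate pair of devices is used for each Bell test \cite{Ma,HRW}, but then the number of devices grows with $m$. Protocols with few devices and no-signalling security exist for key distribution \cite{BCK} and for the amplification of weak sources \cite{Br}. They consume more random bits than they produce.

The papers closest to ours in technique are those of Barrett, Hardy and Kent \cite{BHK} and of Barrett, Colbeck and Kent \cite{BCK}. As they do, we use chained Bell tests \cite{BC,BKP} and take the output from one round hidden among test rounds. The fact that bounds for mutually no-signalling pairs multiply goes back to \cite{Ma,HRW}. The code we use is the cube scheme of Chor, Goldreich, Kushilevitz and Sudan \cite{CGKS}. Our three-device test combines Hardy's paradox \cite{Ha} with entanglement swapping \cite{ZZHE}.

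Upper bounds for non-adaptive protocols were first proved by Coudron, Vidick and Yuen \cite{CVY}. They concern min-entropy, are exponential or doubly exponential, and require assumptions on the user's test. Our bound concerns composable security, is polynomial, and holds for every test.

\section{The model and the main results}\label{sec:model}

Logarithms are in base two, and $[N]=\{1,\dots,N\}$. A \emph{device} has finitely many rounds, each with a finite input alphabet and a finite output alphabet. For a finite set of devices we write $x=(x_j)_j$ and $a=(a_j)_j$, where $x_j$ and $a_j$ are the input and output sequences of device $j$.

\begin{defn}
A \emph{signed box} is a real array $P(a|x)$ such that, for every device $j$ and every $t\geq0$,
\begin{equation}\label{eq:ns}
\sum_{a_j^{>t}}P(a|x)\quad\text{does not depend on }x_j^{>t}.
\end{equation}
It is a \emph{box} if it is nonnegative. Its \emph{mass} is $|P|=\sum_aP(a|x)$, and $P^O$ denotes its marginal on a subset $O$ of the devices.
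\end{defn}

These are the time-ordered no-signalling conditions. They are the linear constraints of causal transport \cite{BBLZ}, imposed for each device separately. Inequalities between arrays are understood entrywise.

A \emph{transcript} $\omega$ lists the inputs and outputs in an initial segment of rounds of each device. Fixing these entries in a box $P$ gives a box $P[\omega]$ on the remaining rounds, whose mass is the probability of $\omega$. If the user follows a deterministic strategy that never queries $O$, then \eqref{eq:ns} gives $\sum_\omega P[\omega]^O=P^O$, where the sum runs over the transcripts of that strategy. On signed boxes we use the norm
\[
\|w\|=\min\{|E|:\ E\text{ is a box and }-E\leq w\leq E\}.
\]
For a box, $\|P\|=|P|$. For any strategy of querying the devices, the total variation of $w$ over the resulting transcripts is at most $\|w\|$.

A \emph{protocol} has a finite seed set $\Rcal$. For each seed $\rho\in\Rcal$ it queries a fixed number of rounds of its devices according to a deterministic strategy, and then either aborts or outputs some $\kappa\in\{0,1\}^m$. It is \emph{non-adaptive} if the inputs depend only on $\rho$. It has \emph{seed length} $s$ if $\Rcal=\{0,1\}^s$.

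Let $P$ be a box on the devices of the protocol and on a further set $O$ of devices. We denote by $v_{\rho,\kappa}$ the sum of $P[\omega]^O$ over the transcripts which, with seed $\rho$, lead to the output $\kappa$. We put $\bar v_\rho=2^{-m}\sum_\kappa v_{\rho,\kappa}$.

\begin{defn}\label{def:sec}
A protocol has \emph{soundness error} $\delta$ if, for all $O$ and $P$,
\[
\frac1{|\Rcal|}\sum_{\rho,\kappa}\|v_{\rho,\kappa}-\bar v_\rho\|\leq\delta\,|P|.
\]
It has \emph{completeness error} $\delta$ if there are non-communicating quantum devices for which, whatever the seed, it aborts with probability at most $\delta$. It has \emph{error} $\delta$ if both properties hold.
\end{defn}

\begin{rem}
The set $O$ is Eve's system. Since the norm stands inside the sum, she may learn the seed and the output before she measures. The definition therefore implies the composable criterion of \cite{Ma}, and it covers Example~\ref{ex:pad}.
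\end{rem}

Let $\alpha_0(m)=\lceil\sqrt m\,\rceil$, and let $\alpha_{j+1}(m)$ be the least $t\geq0$ such that the $t$-fold iterate $\alpha_j^{\circ t}(m)$ is at most $2$. Thus $\alpha_1(m)=\lceil\log\log m\rceil$ for $m\geq2$, and $\alpha_2(m)$ is of order $\log^*m$. For $j\geq1$ these functions are nondecreasing and unbounded, and $\alpha_{j+1}\leq\alpha_j$.

\begin{thm}\label{thm:main}
For every $j\geq1$ there is a constant $c_j$ such that, for all $m\geq1$ and $0<\eps\leq1/2$, there is a protocol with $6j+6$ devices, output length $m$, error $\eps$, and seed length at most
\[
\big(2^{\alpha_j(m)}/\eps\big)^{c_j}.
\]
\end{thm}

\begin{cor}
For every primitive recursive function $f$ there is a $k$ such that, for every $\eps>0$ and all large $s$, some protocol with $k$ devices and error $\eps$ expands $s$ bits to at least $f(s)$ bits.
\end{cor}

\begin{proof}
The functions $A_j(t)=\max\{m:\alpha_j(m)\leq t\}$ satisfy $A_1(t)=2^{2^t}$ and Ackermann's recursion $A_{j+1}(t)=A_j(A_{j+1}(t-1))$. Hence $f(s)\leq A_j(s)$ for some $j$ and all large $s$. Apply Theorem~\ref{thm:main} at level $j+1$ with $m=A_{j+1}(t)$ and $t=\lfloor(\log s)/(2c_{j+1})\rfloor$. For large $s$ the seed length is at most $s$, and $m\geq A_j(A_1(t-1))\geq A_j(s)$.
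\end{proof}

\begin{thm}\label{thm:nonadaptive}\leavevmode
\begin{enumerate}
\item For all integers $r,d\geq1$ there is a $b\geq1$ such that, for all $m\geq1$ and $0<\eps\leq1/2$, there is a non-adaptive protocol with $2r$ devices, output length $m$, error $\eps$, and seed length at most $m^{2/r+1/d}\eps^{-b}$.
\item Every non-adaptive protocol with $k$ devices, seed length $s$, completeness error $1/4$ and soundness error less than $1/2$ has output length
\[
m<k\,2^{k+4}(s+1)^{k+1}.
\]
\end{enumerate}
\end{thm}

\begin{rem}
We do not know whether a fixed number of devices allows unbounded expansion from a fixed seed under Definition~\ref{def:sec}. Our protocols also make no claim to practicality. The honest devices share large entangled registers, they are not designed to tolerate constant noise, and the errors are only polynomially small in the seed length.
\end{rem}

\section{Three elementary protocols}\label{sec:elem}

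A string produced during a protocol is correlated with the devices. We describe it by a family $(P_\rho)_{\rho\in\Rcal}$ of boxes on the unused rounds, where $P_\rho$ is the sum of $P[\omega]$ over the transcripts that produce the value $\rho$ without an abort. The total mass is at most one. The following one-sided notion of secrecy will be carried through the construction.

\begin{defn}\label{def:hidden}
The string is \emph{$(C,\eta)$-hidden} from a set $S$ of devices if there are boxes $U$ and $E_\rho$ on $S$ with
\[
P_\rho^S\leq\frac C{|\Rcal|}\,U+E_\rho\quad\text{for all }\rho,\qquad|U|\leq1,\qquad\sum_\rho|E_\rho|\leq\eta.
\]
\end{defn}

The initial seed is $(1,0)$-hidden from all devices. A string hidden from $S$ is hidden from every subset of $S$, with the same parameters.

\begin{lem}\label{lem:hidden}\leavevmode
\begin{enumerate}
\item If a string in $\{0,1\}^\ell$ is $(C,\eta)$-hidden from $S$ and $Q\leq2^\ell$, then its residue modulo $Q$ is $(2C,\eta)$-hidden from $S$.
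\item Let a protocol on the devices $D$ have soundness error $\delta$, and let $O$ be disjoint from $D$. If its seed is $(C,\eta)$-hidden from $D\cup O$, then its output is $(C,\eta+C\delta)$-hidden from $O$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) holds because each residue has at most $2\cdot2^\ell/Q$ preimages.

For (ii), write $\Phi_{\rho,\kappa}(P)=v_{\rho,\kappa}$. These maps are linear and order preserving, and $\sum_\kappa|\Phi_{\rho,\kappa}(P)|\leq|P|$ for every box $P$. Let $U$ and $E_\rho$ be as in Definition~\ref{def:hidden}. Soundness, applied to $U$, gives boxes $E'_\kappa$ with $\sum_\kappa|E'_\kappa|\leq\delta$ and
\[
\frac1{|\Rcal|}\sum_\rho\Phi_{\rho,\kappa}(U)\leq2^{-m}U'+E'_\kappa,\qquad\text{where }U'=\frac1{|\Rcal|}\sum_{\rho,\kappa}\Phi_{\rho,\kappa}(U).
\]
Here $|U'|\leq1$, and $\sum_\rho\Phi_{\rho,\kappa}(P_\rho)\leq C2^{-m}U'+CE'_\kappa+\sum_\rho\Phi_{\rho,\kappa}(E_\rho)$.
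\end{proof}

\subsection{Cut and choose}\label{sec:cut}

Our three protocols follow a common scheme. There are $r$ disjoint groups of devices, and each group is used for $N$ rounds. A \emph{test} consists of one input for each device of a group, together with a set of joint outputs which are declared to fail. We fix a finite list $\mathcal T$ of tests, and one further tuple of inputs, called the \emph{generating input}.

For each group $p$, the seed contains an index $i_p\in[N]$ and tests $\tau_{p,1},\dots,\tau_{p,N}\in\mathcal T$. Thus $|\Rcal|=(N|\mathcal T|^N)^r$. In the rounds $t<i_p$ the group is given the test $\tau_{p,t}$. From round $i_p$ on it is given the generating input. At the end, the protocol aborts if any test was failed. Otherwise it computes its output from the answers in the rounds $i_p$, and ignores the later answers. Such a protocol is non-adaptive.

Given a box $P$ and a seed $\rho$, let $P^{[\rho]}$ be the sum of $P[\omega]$ over the transcripts of the test rounds in which all tests are passed. We marginalize the rounds after $i_p$, so that each group has exactly one round left in $P^{[\rho]}$. Let $W_\rho(P)$ be the mass, under $P^{[\rho]}$, of the event that \emph{every} group fails when the groups are given independent uniform tests in that round. The functional $W_\rho$ is linear, depends only on the marginal on the groups, and satisfies $0\leq W_\rho(P)\leq|P|$ on boxes.

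\begin{lem}\label{lem:cut}
If the seed is $(C,\eta)$-hidden from the union of the groups, then
\[
\sum_\rho W_\rho(P_\rho)\leq\eta+CN^{-r}.
\]
\end{lem}

\begin{proof}
We have $\sum_\rho W_\rho(E_\rho)\leq\eta$, so it suffices to show that the average of $W_\rho(U)$ is at most $N^{-r}$. Consider the experiment in which all $N$ rounds of all groups of $U$ are independent uniform tests. For fixed $(i_1,\dots,i_r)$, the average of $W_\rho(U)$ over the tests is the mass of the event that, for every $p$, group $p$ fails for the first time in round $i_p$. These $N^r$ events are disjoint.
\end{proof}

\subsection{Chained tests and polynomial expansion}\label{sec:chain}

Here a group is a pair of devices $A,B$ with outputs in $\FF_2^m$. Fix an integer $M\geq1$. For $g\in\FF_2^m$ and $0\leq l\leq2M$ there is a \emph{setting} $(g,l)$, which is an input for $A$ if $l$ is even and for $B$ if $l$ is odd. All the settings $(g,0)$ and $(g,2M)$ are one and the same input of $A$, denoted by $0$. Let $Y_l$ be the output at the setting $(g,l)$ for $l<2M$, and let $Y_{2M}$ be the output at $(g,2M)$ plus $g$.

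For $l\in[2M]$, the \emph{test} $(g,l)$ uses the settings $(g,l-1)$ and $(g,l)$, and fails if $Y_{l-1}\neq Y_l$. The generating input is $0$ for $A$ and any fixed input for $B$.

In each round the honest devices use a new maximally entangled state $2^{-m/2}\sum_ae_a\otimes e_a$. For $g\neq0$ choose a real matrix $J_g$ with $J_ge_a=\pm e_{a+g}$ and $J_g^2=-I$, and put $J_0=0$. At the setting $(g,l)$, the value $Y_l$ is obtained by measuring in the orthonormal basis $\big(\exp(l\pi J_g/4M)\,e_a\big)_a$. For $l=2M$ this is the standard basis, up to signs and the shift by $g$, as required. Every test is then failed with probability at most $\sin^2(\pi/4M)\leq M^{-2}$.

Let $w$ be a signed box on one round of the pair and on $O$. We write $w_a$ for the signed box on $O$ which corresponds to the input $0$ and the output $a$ of $A$. For a test $\tau$ we put $F_\tau(w)=\sum_\omega\|w[\omega]\|$, where the sum is over the failing transcripts of $\tau$.

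\begin{lem}\label{lem:chain}
For every $g$ we have $\sum_a\|w_a-w_{a+g}\|\leq2\sum_{l=1}^{2M}F_{(g,l)}(w)$.
\end{lem}

\begin{proof}
By \eqref{eq:ns}, the signed box $w[Y_l=a]$ on $O$ does not depend on the input of the other device. Hence
\[
w[Y_{l-1}=a]-w[Y_l=a]=\sum_{a'\neq a}\big(w[Y_{l-1}=a,Y_l=a']-w[Y_{l-1}=a',Y_l=a]\big).
\]
The sum over $a$ of the norms of these differences is at most $2F_{(g,l)}(w)$. Now sum over $l$, using $w[Y_0=a]=w_a$ and $w[Y_{2M}=a]=w_{a+g}$.
\end{proof}

The \emph{closing protocol} is the scheme of Section~\ref{sec:cut} with one pair and with all the tests $(g,l)$. Its output is the answer of $A$. It has completeness error $N/M^2$. It does not expand its seed, but it will turn a hidden string into a secure one.

\begin{lem}\label{lem:close}
In the closing protocol, $\sum_\kappa\|v_{\rho,\kappa}-\bar v_\rho\|\leq4M\,W_\rho(P)$ for every box $P$ and every seed $\rho$.
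\end{lem}

\begin{proof}
Write $v_{\rho,\kappa}-\bar v_\rho=2^{-m}\sum_g(v_{\rho,\kappa}-v_{\rho,\kappa+g})$ and apply Lemma~\ref{lem:chain} to $P^{[\rho]}$.
\end{proof}

To obtain expansion we test far fewer directions $g$, and compensate by using several pairs.

\begin{proof}[Proof of Theorem~\ref{thm:nonadaptive}(i)]
Let $n=\lceil m^{1/d}\rceil$ and identify $[m]$ with a subset of $[n]^d$. For $u=(u_1,\dots,u_d)\in(\FF_2^n)^d$, let $g(u)\in\FF_2^m$ be the restriction of $u_1\otimes\dots\otimes u_d$ to these coordinates. We use the scheme of Section~\ref{sec:cut} with $r$ pairs and with the tests $(g(u),l)$, listed once for each $(u,l)$. The output is $a_1+\dots+a_r$, where $a_p$ is the answer of the device $A$ of pair $p$.

A unit vector $e\in\FF_2^m$ is the restriction of a product $e'_1\otimes\dots\otimes e'_d$ of unit vectors. For $I\subseteq[d]$ let $u^I$ be obtained from $u$ by adding $e'_i$ to $u_i$ for all $i\in I$. By multilinearity $e=\sum_Ig(u^I)$, and each $u^I$ is uniform when $u$ is. The triangle inequality and Lemma~\ref{lem:chain} therefore give, for every signed box $w$ on one pair and $O$,
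\begin{equation}\label{eq:onepair}
\sum_a\|w_a-w_{a+e}\|\leq2^{d+2}M\;\EE_\tau F_\tau(w),
\end{equation}
where $\tau$ is a uniform test from our list.

Fix a box $P$ and a seed $\rho$, and drop $\rho$ from the notation for $v$. Let $w_{a_1,\dots,a_r}$ be the box on $O$ obtained from $P^{[\rho]}$ with the generating inputs and the answers $a_1,\dots,a_r$. Let $\Delta_p$ be the difference operator in the direction $e$ in the variable $a_p$. We apply \eqref{eq:onepair} to the pairs one after the other. This is legitimate, because fixing transcripts of the other pairs, or taking differences in their outputs, leaves a signed box. We obtain
\[
\sum_{a_1,\dots,a_r}\|\Delta_1\cdots\Delta_r\,w_{a_1,\dots,a_r}\|\leq(2^{d+2}M)^r\,W_\rho(P).
\]
The sum of $\Delta_1\cdots\Delta_r\,w_{a_1,\dots,a_r}$ over $a_1+\dots+a_r=\kappa$ equals $2^{r-1}(v_\kappa-v_{\kappa+e})$. Moreover, averaging $v$ over the $m$ coordinates of $\kappa$ one at a time shows that
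\[
\sum_\kappa\|v_\kappa-\bar v\|\leq\frac12\sum_e\sum_\kappa\|v_\kappa-v_{\kappa+e}\|.
\]
Hence $\sum_\kappa\|v_\kappa-\bar v\|\leq m(2^{d+1}M)^rW_\rho(P)$. By Lemma~\ref{lem:cut}, the soundness error is at most $m(2^{d+1}M/N)^r$. The completeness error is at most $rN/M^2$.

Put $K=(2m/\eps)^{1/r}$, $M=\lceil2^{d+2}rK/\eps\rceil$ and $N=\lceil2^{d+1}MK\rceil$. The two errors are then at most $\eps/2$ and $\eps$ respectively, and
\[
\log|\Rcal|\leq rN(dn+\log M+2)=O_{r,d}\big(m^{2/r+1/d}\eps^{-4}\big).
\]
We obtain $\rho$ by reducing $\lceil\log|\Rcal|\rceil$ uniform bits modulo $|\Rcal|$, which at most doubles the soundness error. Since $\eps\leq1/2$, the implied constant can be absorbed into $\eps^{-b}$.
\end{proof}

\subsection{A decoupling protocol with three devices}\label{sec:hardy}

The closing protocol only needs a seed hidden from its own pair. By Lemmas~\ref{lem:cut} and~\ref{lem:close}, however, it multiplies the error of this seed by $4M$, and $M$ must be large for honest devices to pass. We now replace this factor by an absolute constant. In exchange, the output is only hidden in the sense of Definition~\ref{def:hidden}.

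The group consists of three devices $A,B,D$. Fix $n\geq2$, and identify $\{0,1\}^n$ both with the field $\FF_{2^n}$ and with $\{0,1\}^{n-2}\times\mathbb Z_4$. A \emph{frame} is a pair $f=(\pi,z)$, where $\pi$ is an invertible affine map of the field and $z\in\mathbb Z_4$. Given $f$, we write $\pi(b)=(\blk b,\pos b)$ and speak of the \emph{block} and the \emph{position} of $b$. Let $e_0,\dots,e_3$ be the standard basis of $\mathbb R^4$, and let $\Xi=\{\pm e_1,\pm e_2,\pm e_3\}$.

On input $0$, device $A$ outputs $a\in\mathbb Z_4$ and device $B$ outputs $b\in\FF_{2^n}$. They also accept inputs in $\{\text{frames}\}\times\Xi$, for which one fixed output symbol is read as ``yes'' and all others as ``no''. Device $D$ receives a frame, and outputs a block $u$ together with a label in $\Xi^2\cup\{*\}$.

For each frame $f$ there are $1+3\cdot36=109$ tests. In all of them $D$ receives $f$. In the table, $y=(\xi,\zeta)$ ranges over $\Xi^2$.

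\begin{center}
\begin{tabular}{c|c|c|p{8.2cm}}
test & $A$ & $B$ & fails if\\ \hline
$(f,1)$ & $0$ & $0$ & $a=z$ and $\pos b=0$, but $u\neq\blk b$ or the label is $*$\\
$(f,y,2)$ & $0$ & $(f,\zeta)$ & the label is $y$ and $a=z$, but $B$ says no\\
$(f,y,3)$ & $(f,\xi)$ & $(f,\zeta)$ & the label is $y$ and $B$ says yes, but $A$ says no\\
$(f,y,4)$ & $(f,\xi)$ & $0$ & the label is $y$ and $A$ says yes, but $\blk b\neq u$ or $\pos b=0$
\end{tabular}
\end{center}

The generating input is $0$ for $A$ and $B$, and a fixed frame for $D$. The \emph{decoupling protocol} is the scheme of Section~\ref{sec:cut} with this single group, and its output is $b$. There are fewer than $2^{2n+9}$ tests, so its seed set has at most $2^{7Nn}$ elements.

\begin{lem}
There are quantum devices which pass all these tests with certainty.
\end{lem}

\begin{proof}
In each round, $D$ shares a maximally entangled state of dimension $4$ with $A$, and one of dimension $2^n$ with $B$. On input $0$, the devices $A$ and $B$ measure in the standard basis. Given a frame, a device relabels its registers by $a\mapsto a-z$ and $b\mapsto\pi(b)$. We call $a-z$ the position of $a$. For $y=(\xi,\zeta)$ let
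\[
\psi_y=e_0\otimes e_0+e_0\otimes\zeta+\xi\otimes e_0-3\,\xi\otimes\zeta .
\]
Let $\Pi_0$ be the projection onto $e_0$, and let $\Pi_1=I-\Pi_0$. The cross terms cancel when we average over signs, so
\[
\frac1{36}\sum_y\psi_y\psi_y^{\mathsf T}=I-\frac23(\Pi_0\otimes\Pi_1+\Pi_1\otimes\Pi_0).
\]
The operators $\psi_y\psi_y^{\mathsf T}/36$ and $\frac23(\Pi_0\otimes\Pi_1+\Pi_1\otimes\Pi_0)$ thus form a measurement, whose outcomes we label $y$ and $*$. Device $D$ measures the block, and applies this measurement to its two position registers. On input $(f,\xi)$, device $A$ measures the projection onto $e_0-\xi$. On input $(f,\zeta)$, device $B$ measures the projection of its position register onto $e_0+\zeta$.

The block held by $B$ always equals $u$. Given the label $*$, the positions of $A$ and $B$ are never both zero. This settles the first test. Given the label $y$, the position registers of $A$ and $B$ are in a state proportional to $\psi_y$. The three remaining tests then follow from
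\[
(e_0^{\mathsf T}\otimes I)\psi_y=e_0+\zeta,\qquad
\big(I\otimes(e_0+\zeta)^{\mathsf T}\big)\psi_y=2(e_0-\xi),\qquad
\big((e_0-\xi)^{\mathsf T}\otimes I\big)\psi_y=4\zeta .\qedhere
\]
\end{proof}

\begin{prop}\label{prop:decouple}
Let $\Lambda=2^{11}$. If the seed of the decoupling protocol is $(C,\eta)$-hidden from its three devices, then its output is $\big(16,\Lambda(\eta+C/N)\big)$-hidden from the set of all other devices.
\end{prop}

\begin{proof}
Let $O$ be the set of the other devices. First consider a box $P$ on one round of the group and on $O$. Let $\phi$ be the mass of the event that a uniform test is failed. We write $P[\,\cdot\,]$ for the box on $O$ associated with an event. Fix a frame $f$, which is given to $D$ throughout, and a block $u$. The four kinds of tests give in turn
\begin{align*}
P[a=z,\ \pi(b)=(u,0)]
&\leq\sum_{y}P[a=z,\ D\text{ outputs }(u,y)]+E^1\\
&\leq\sum_{y=(\xi,\zeta)}P[B\text{ says yes to }(f,\zeta),\ D\text{ outputs }(u,y)]+E^2\\
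&\leq\sum_{y=(\xi,\zeta)}P[A\text{ says yes to }(f,\xi),\ D\text{ outputs }(u,y)]+E^3\\
&\leq P[\blk b=u,\ \pos b\neq0]+E_{f,u}.
\end{align*}
At each step, \eqref{eq:ns} allows us to change the input of a device whose output does not occur in the event. The error terms are the accumulated boxes of the failure events, restricted to $\blk b=u$ for the first test, and to the block $u$ being reported by $D$ for the other tests. Consequently $\EE_f\sum_u|E_{f,u}|\leq109\,\phi$.

Now fix $\kappa\in\FF_{2^n}$. Apply the inequality with $u=\blk\kappa$, multiply it by $1_{\{\pos\kappa=0\}}$, and average over a uniform frame. The left side becomes $P[b=\kappa]/16$. For $\kappa'\neq\kappa$, the pair $(\pi(\kappa),\pi(\kappa'))$ is uniform among pairs of distinct points. So the probability that $\kappa$ has position zero and $\kappa'$ lies in the same block is $\frac14\cdot\frac3{2^n-1}$. Since $12/(2^n-1)\leq16\cdot2^{-n}$, we get
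\[
P[b=\kappa]\leq16\cdot2^{-n}P^O+E_\kappa,\qquad E_\kappa=16\,\EE_f\big[1_{\{\pos\kappa=0\}}E_{f,\blk\kappa}\big].
\]
Each block contains exactly one point of position zero. Hence $\sum_\kappa|E_\kappa|\leq16\cdot109\,\phi\leq\Lambda\phi$.

Apply this to $P_\rho^{[\rho]}$, for which $\phi=W_\rho(P_\rho)$, and sum over $\rho$. The box $\sum_\rho(P_\rho^{[\rho]})^O$ has mass at most one. By Lemma~\ref{lem:cut}, the error terms have total mass at most $\Lambda(\eta+C/N)$.
\end{proof}

\section{Reusing the devices}\label{sec:iterate}

We show that six additional devices allow any expanding protocol to be iterated. The cost of $T$ iterations is a seed of length $2^{O(T)}$.

\begin{prop}\label{prop:iterate}
Let $\lambda:\NN\to[1,\infty)$ and $b\geq1$. Assume that for all $m$ and $0<\eps\leq1/2$ there is a protocol with $k$ devices, output length $m$, error $\eps$ and seed length at most $\lambda(m)\eps^{-b}$. Let $\mu:\NN\to\NN$ be nondecreasing, with $\mu\geq\lambda^{11/10}$ and $\mu(\ell)\leq\ell$ for all $\ell\geq\ell_*$.

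Then there is a constant $c$, depending only on $b$ and $\ell_*$, with the following property. If $T\geq1$, $\mu^{\circ T}(m^2)\leq\ell_*$ and $0<\eps\leq1/2$, there is a protocol with $k+6$ devices, output length $m$, error $\eps$ and seed length at most $(2^T/\eps)^c$.
\end{prop}

\begin{proof}
\emph{Step 1: the protocol.} Divide the devices into a set $H$ of size $k$ and two triples. Let $G_t$ denote the first triple for odd $t$ and the second triple for even $t$. Put
\[
M_0=\lceil1024/\eps^2\rceil,\qquad N_0=\lceil256M_0/\eps\rceil,\qquad N=\lceil264\,\Lambda^TM_0/\eps\rceil .
\]
The closing protocol with parameters $m,M_0,N_0$ has $N_0(2^{m+1}M_0)^{N_0}$ seeds. Let $\ell_T$ be the logarithm of this number, rounded up. For $t=T,\dots,1$ define
\[
n_t=\lfloor\lambda(\ell_t)N^b\rfloor,\qquad\ell_{t-1}=7Nn_t .
\]
The seed $R_0$ has $\ell_0$ bits. For $t=1,\dots,T$ the user does the following.
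\begin{enumerate}
\item[(a)] Run the decoupling protocol on $G_t$, with $N$ rounds and output length $n_t$. Its seed is $R_{t-1}$, reduced modulo the size of the seed set.
\item[(b)] Use the result as the seed of the given protocol on $H$, with output length $\ell_t$ and error $1/N$, leaving any surplus bits unused. Call the output $R_t$.
\end{enumerate}
Finally, the user runs the closing protocol on two devices of $G_{T+1}$, with $R_T$, suitably reduced, as its seed. Each stage uses new rounds of its devices, and an abort in any stage aborts the whole protocol.

\emph{Step 2: completeness.} The honest devices use new entangled states in each stage. Whatever the seeds of the stages, the probability of an abort is at most $T/N+N_0/M_0^2\leq\eps$.

\emph{Step 3: soundness.} Start from a box of mass one. We claim that $R_t$ is $(16,\eta_t)$-hidden from $G_{t+1}$, where
\[
\eta_0=0,\qquad\eta_t=\Lambda\Big(\eta_{t-1}+\frac{32}N\Big)+\frac{16}N .
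\]
This is clear for $t=0$. If it holds for $t-1$, then by Lemma~\ref{lem:hidden}(i) the seed in (a) is $(32,\eta_{t-1})$-hidden from $G_t$. By Proposition~\ref{prop:decouple}, the output of (a) is $\big(16,\Lambda(\eta_{t-1}+32/N)\big)$-hidden from $H\cup G_{t+1}$. Lemma~\ref{lem:hidden}(ii), with $O=G_{t+1}$, then gives the claim for $t$. Solving the recursion, we find $\eta_T\leq33\Lambda^T/N\leq\eps/(8M_0)$.

Now let $O$ be any set of devices outside the protocol. Let $P_{\sigma,\rho}$ be the box just before the closing stage, on the event that the initial seed is $\sigma$ and the closing seed is $\rho$. We include in it the probability $2^{-\ell_0}$ of $\sigma$. The family $P_\rho=\sum_\sigma P_{\sigma,\rho}$ is $(32,\eta_T)$-hidden from the closing pair. Apply Lemma~\ref{lem:close} to each $P_{\sigma,\rho}$, and then Lemma~\ref{lem:cut}. The left side of the soundness condition is at most
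\[
4M_0\sum_{\sigma,\rho}W_\rho(P_{\sigma,\rho})=4M_0\sum_\rho W_\rho(P_\rho)\leq4M_0\Big(\eta_T+\frac{32}{N_0}\Big)\leq\eps .
\]

\emph{Step 4: the seed length.} For an absolute constant $c_0$ we have $\ell_T\leq m\eps^{-c_0}\leq\max(m^2,N^{2c_0})$. Moreover
\[
\ell_{t-1}\leq N^{b+2}\lambda(\ell_t)\leq\max\big(N^{11(b+2)},\lambda(\ell_t)^{11/10}\big).
\]
Let $L$ be the least integer which is at least $\ell_*$, $N^{2c_0}$ and $N^{11(b+2)}$. Since $\mu$ is nondecreasing and $\mu(L)\leq L$, downward induction gives $\ell_t\leq\max\big(L,\mu^{\circ(T-t)}(m^2)\big)$. Thus $\ell_0\leq L$, and $L\leq(2^T/\eps)^c$ for a suitable $c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Theorem~\ref{thm:nonadaptive}(i), with $r=3$ and $d=6$, provides protocols with six devices and $\lambda(m)=m^{5/6}$. Take $\mu(\ell)=\lceil\ell^{11/12}\rceil$. For a sufficiently large constant $\ell_*$, Proposition~\ref{prop:iterate} applies with $T=O(1+\alpha_1(m))$. This proves the case $j=1$.

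Assume the statement for some $j\geq1$, and take $\lambda=2^{c_j\alpha_j}$ and $\mu=2^{c'\alpha_j}$, with an integer $c'\geq11c_j/10$. Since $\alpha_j\leq\alpha_1$, we have $\mu(\ell)\leq(2\log\ell)^{c'}$ for $\ell\geq2$. As $\alpha_j$ tends to infinity, there is a constant $\ell_*\geq3$ such that, for all $\ell\geq\ell_*$,
\[
\mu(\ell)\leq\mu(\ell^2)\leq\ell,\qquad\mu^{\circ3}(\ell)\leq\big(2c'\log(2c'\alpha_j(\ell))\big)^{c'}\leq\alpha_j(\ell).
\]
By monotonicity, $\mu(m^2)\leq\max(m,\ell_*)$, and $\mu^{\circ3}(\max(\ell,\ell_*))\leq\max(\alpha_j(\ell),\ell_*)$ for every $\ell$. Hence $\mu^{\circ T}(m^2)\leq\ell_*$ for $T=1+3\alpha_{j+1}(m)$. Proposition~\ref{prop:iterate} now gives the statement for $j+1$.
\end{proof}

\section{The limit of non-adaptive protocols}\label{sec:upper}

It remains to prove Theorem~\ref{thm:nonadaptive}(ii). Eve would like to reweight the honest box by the indicator that the output equals her candidate $\kappa$. This reweighting violates \eqref{eq:ns}. We smooth the indicator until the violation is small, and then repair it by letting the devices halt with small probability.

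\begin{proof}[Proof of Theorem~\ref{thm:nonadaptive}(ii)]
Let $P$ be a box of mass one which is accepted with probability at least $3/4$. Put $L=2^{k+3}(s+1)^k$, and suppose that $m\geq k2^{k+4}(s+1)^{k+1}$. Then $m\geq2skL+4$.

Let $X_j$ be the set of input sequences that the protocol can give to device $j$, so that $|X_j|\leq2^s$. We first work with inputs in $X=\prod_jX_j$, and we add a symbol $\bot$ to each output alphabet.

\emph{Step 1: a linear map that enforces causality.} Consider a single device $j$, and view $X_j$ as the set of leaves of its prefix tree. As in the heavy path decomposition \cite{ST}, choose at each inner node one child with the largest number of leaves. Call the edge to it \emph{heavy}, and all other edges \emph{light}. Each $x\in X_j$ has at most $s$ light edges, and the tree has $|X_j|-1$ light edges in total.

For $0\leq l\leq s$, let $\tau_l(x)$ be the number of rounds before the $(l+1)$-th light edge of $x$, or the total number of rounds if there is no such edge. Let $x^l$ follow $x$ for $\tau_l(x)$ rounds, and heavy edges afterwards. Then $x^s=x$, and $x^0$ does not depend on $x$. The set $\Theta_j$ of all values $\tau_l(x)$ has at most $2^s$ elements.

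Let $Q$ be any real array, and let $l\leq l'$. Define $(H_{l,l'}Q)(\cdot|x)$ to be the image of $Q(\cdot|x^{l'})$ under the map that replaces all outputs after round $\tau_l(x)$ by $\bot$. Thus $H_{s,s}$ is the identity. Put
\begin{equation}\label{eq:Pi}
\Gamma=H_{0,0}+\sum_{l=1}^s(H_{l,l}-H_{l-1,l})=\sum_{l=0}^s\nabla_l,
\end{equation}
where $\nabla_s$ is the identity and $\nabla_l=H_{l,l}-H_{l,l+1}$ for $l<s$.

We claim that $\Gamma Q$ satisfies \eqref{eq:ns} for device $j$. Consider the marginal of $(H_{l,l}-H_{l-1,l})Q(\cdot|x)$ on the first $t$ outputs. If $x$ has at least $l$ light edges in the first $t$ rounds, then $x^l$, $\tau_{l-1}(x)$ and $\min(\tau_l(x),t)$ are determined by $x^{\leq t}$. If it has fewer, then $\tau_l(x)\geq\tau_{l-1}(x)\geq t$ and the marginal vanishes. In both cases the marginal depends only on $x^{\leq t}$. The same holds for $H_{0,0}Q$, because $x^0$ is constant. This proves the claim.

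From now on $\Gamma$ denotes the tensor product of these maps over the $k$ devices. It sends every array to a signed box. For $\bm l\in\{0,\dots,s\}^k$ let $P_{\bm l}=\big(\bigotimes_jH_{l_j,l_j}\big)P$. This is the box of mass one which behaves like $P$, except that device $j$ outputs $\bot$ from its $(l_j+1)$-th light edge on. Define
\[
B=\frac{2^{k-1}}L\sum_{\bm l}P_{\bm l},\qquad\text{so that }|B|=\frac1{16}.
\]

\emph{Step 2: almost causal weights.} For $t\in\Theta=\prod_j\Theta_j$, write $x\sim_tx'$ if $x_j$ and $x'_j$ agree in the first $t_j$ rounds for every $j$. In that case $P(\cdot|x)$ and $P(\cdot|x')$ have the same marginal on $a^{\leq t}$. For a function $h(x,a)$, let $\EE_x[h\,|\,a^{\leq t}]$ be the conditional expectation of $h(x,\cdot)$ under $P(\cdot|x)$, taken to be zero on null events. Suppose that
\begin{equation}\label{eq:almost}
\big|\EE_x[h\,|\,a^{\leq t}]-\EE_{x'}[h\,|\,a^{\leq t}]\big|\leq1/L\qquad\text{whenever }t\in\Theta\text{ and }x\sim_tx'.
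\end{equation}
We claim that
\begin{equation}\label{eq:repair}
-B\leq\Gamma(hP)-hP\leq B .
\end{equation}
By \eqref{eq:Pi}, the middle expression is the sum of $\big(\bigotimes_j\nabla_{l_j}\big)(hP)$ over $\bm l\neq(s,\dots,s)$. Fix such an $\bm l$ and an input $x$, and let $t_j=\tau_{l_j}(x_j)$. The corresponding term equals $P_{\bm l}$ times an alternating sum of conditional expectations $\EE_{x'}[h\,|\,a^{\leq t}]$ with $x'\sim_tx$. This sum has at most $2^k$ terms, half of them with each sign. By \eqref{eq:almost} its absolute value is at most $2^{k-1}/L$, which proves \eqref{eq:repair}.

\emph{Step 3: smoothing the indicator.} Let $h^0_\kappa(x,a)=1$ if some seed has the inputs $x$ and produces the output $\kappa$ from the answers $a$. Otherwise let $h_\kappa^0(x,a)=0$. Define
\[
h^{i+1}_\kappa(x,a)=\max_{t\in\Theta}\ \max_{x'\sim_tx}\EE_{x'}[h^i_\kappa\,|\,a^{\leq t}],\qquad h_\kappa=\frac1L\sum_{i=0}^{L-1}h^i_\kappa .
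\]
These functions take values in $[0,1]$. Taking $t$ maximal shows that $h_\kappa\geq h^0_\kappa$ on the support of $P$. If $x\sim_tx'$, then $\EE_x[h^{i+1}_\kappa\,|\,a^{\leq t}]\geq\EE_{x'}[h^i_\kappa\,|\,a^{\leq t}]$. Averaging over $i$, and using the symmetry between $x$ and $x'$, shows that $h_\kappa$ satisfies \eqref{eq:almost}.

We have $\sum_\kappa h^0_\kappa\leq2^s$, and the maximum in the definition of $h_\kappa^{i+1}$ has at most $2^{2sk}$ terms. Bounding the maximum by the sum gives $\sum_\kappa\EE_xh^i_\kappa\leq2^{s+2ski}$ for every $x$. Therefore
\begin{equation}\label{eq:small}
2^{-m}\sum_\kappa\EE_xh_\kappa\leq2^{2skL-m}\leq\frac1{16}.
\end{equation}

\emph{Step 4: the attack.} Eve's device has an input $\kappa\in\{0,1\}^m$ and answers yes or no. Define
\[
\widetilde P(\cdot,\text{yes}\,|\,\cdot,\kappa)=\tfrac89\big(\Gamma(h_\kappa P)+B\big),\qquad
\widetilde P(\cdot,\text{no}\,|\,\cdot,\kappa)=\tfrac89\big(P-\Gamma(h_\kappa P)+B\big).
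\]
By \eqref{eq:repair}, these arrays dominate $\frac89h_\kappa P$ and $\frac89(1-h_\kappa)P$ respectively, so they are nonnegative. Each satisfies \eqref{eq:ns} for the $k$ devices. Their sum $\frac89(P+2B)$ has mass one and does not depend on $\kappa$. Thus $\widetilde P$ is a box.

To return to the original alphabets, each device replaces $\bot$ by a fixed output symbol. If its inputs ever leave its tree, it acts as if they followed heavy edges from that point on. These local causal operations preserve \eqref{eq:ns} and the lower bounds just stated.

If Eve's input is the true output, the probability that the protocol accepts and she answers yes is at least $\frac89\cdot\frac34$. If her input is an independent uniform string, then by \eqref{eq:repair} and \eqref{eq:small} this probability is at most $\frac89\big(\frac1{16}+2|B|\big)=\frac89\cdot\frac3{16}$. The difference is at least $1/2$, and it is a lower bound for the soundness error.
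\end{proof}

\begin{rem}
The attack does not use the seed, and it needs the completeness condition only on average over the seed. The bound therefore also holds for weaker definitions in which the seed stays secret for ever, or in which the honest devices may be arbitrary no-signalling boxes.
\end{rem}

\begin{thebibliography}{99}
\small
\bibitem{AT} R. Arnon-Friedman and A. Ta-Shma. Limits of privacy amplification against nonsignaling memory attacks. \emph{Phys. Rev. A} 86, 062333, 2012.
\bibitem{BBLZ} J. Backhoff, M. Beiglb\"ock, Y. Lin and A. Zalashko. Causal transport in discrete time and applications. \emph{SIAM J. Optim.} 27, 2017.
\bibitem{BCK} J. Barrett, R. Colbeck and A. Kent. Unconditionally secure device-independent quantum key distribution with only two devices. \emph{Phys. Rev. A} 86, 062326, 2012.
\bibitem{BHK} J. Barrett, L. Hardy and A. Kent. No signaling and quantum key distribution. \emph{Phys. Rev. Lett.} 95, 010503, 2005.
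\bibitem{BKP} J. Barrett, A. Kent and S. Pironio. Maximally nonlocal and monogamous quantum correlations. \emph{Phys. Rev. Lett.} 97, 170409, 2006.
\bibitem{Br} F. Brand\~ao et al. Realistic noise-tolerant randomness amplification using finite number of devices. \emph{Nature Commun.} 7, 11345, 2016.
\bibitem{BC} S. Braunstein and C. Caves. Wringing out better Bell inequalities. \emph{Ann. Phys.} 202, 1990.
\bibitem{CGKS} B. Chor, O. Goldreich, E. Kushilevitz and M. Sudan. Private information retrieval. \emph{J. ACM} 45, 1998.
\bibitem{CSW} K.-M. Chung, Y. Shi and X. Wu. Physical randomness extractors. arXiv:1402.4797.
\bibitem{CK} R. Colbeck and A. Kent. Private randomness expansion with untrusted devices. \emph{J. Phys. A} 44, 095305, 2011.
\bibitem{CVY} M. Coudron, T. Vidick and H. Yuen. Robust randomness amplifiers: upper and lower bounds. \emph{RANDOM}, 2013. arXiv:1305.6626.
\bibitem{CY} M. Coudron and H. Yuen. Infinite randomness expansion with a constant number of devices. \emph{STOC}, 2014. arXiv:1310.6755.
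\bibitem{FGS} S. Fehr, R. Gelles and C. Schaffner. Security and composability of randomness expansion from Bell inequalities. \emph{Phys. Rev. A} 87, 012335, 2013.
\bibitem{HRW} E. H\"anggi, R. Renner and S. Wolf. Efficient device-independent quantum key distribution. \emph{EUROCRYPT}, 2010.
\bibitem{Ha} L. Hardy. Nonlocality for two particles without inequalities for almost all entangled states. \emph{Phys. Rev. Lett.} 71, 1665, 1993.
\bibitem{Ma} Ll. Masanes. Universally composable privacy amplification from causality constraints. \emph{Phys. Rev. Lett.} 102, 140501, 2009.
\bibitem{MS} C. Miller and Y. Shi. Robust protocols for securely expanding randomness and distributing keys using untrusted quantum devices. \emph{J. ACM} 63, 2016.
\bibitem{Pir} S. Pironio et al. Random numbers certified by Bell's theorem. \emph{Nature} 464, 1021, 2010.
\bibitem{RLW} R. Ramanathan, Y. Liu and Y. Wu. Accumulation of device-independent quantum randomness against time-ordered no-signalling adversaries. arXiv:2506.17020.
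\bibitem{SW} B. Salwey and S. Wolf. Stronger attacks on causality-based key agreement. \emph{ISIT}, 2016.
\bibitem{ST} D. Sleator and R. Tarjan. A data structure for dynamic trees. \emph{J. Comput. System Sci.} 26, 1983.
\bibitem{VV} U. Vazirani and T. Vidick. Certifiable quantum dice. \emph{STOC}, 2012.
\bibitem{ZZHE} M. \.Zukowski, A. Zeilinger, M. Horne and A. Ekert. ``Event-ready-detectors'' Bell experiment via entanglement swapping. \emph{Phys. Rev. Lett.} 71, 4287, 1993.
\end{thebibliography}

\end{document}
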